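\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\parity}{\textsc{$\alpha$-Matroid Parity}}
\newcommand{\subparity}{\textsc{Submodular $\alpha$-Matroid Parity}}

\begin{document}

\title{Submodular $\alpha$-Matroid Parity:\\ An Asymptotically Optimal Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Agrawal et al.~(ISAAC 2016) solved simultaneous acyclicity problems on edge colored graphs by reducing them to \parity{}. In this problem the ground set of a matroid is partitioned into blocks of size $\alpha$, and we look for many blocks whose union is independent. We determine how well it can be approximated in polynomial time. For every $\eps>0$ and all sufficiently large $\alpha$, we give a randomized $(1/4+\eps)\alpha$-approximation algorithm. It works for any matroid given by an independence oracle and for any monotone submodular objective, and $\alpha$ may be part of the input. The best previous ratios were $\alpha/2+\eps$ for the cardinality objective (Lee, Sviridenko and Vondr\'ak) and $\alpha/2+o(\alpha)$ for linear and submodular objectives (Singer and Thiery). The constant $1/4$ is optimal by lower bounds of Hajiaghayi and Mittal, who attained it for linear objectives over matchoids. As a special case we settle the leading constant for maximizing a monotone submodular function over $\alpha$ matroids, a problem that goes back to Fisher, Nemhauser and Wolsey (1978). Our main tool is an approximate exchange theorem for arbitrary matroids.
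\end{abstract}

\section{Introduction}

Selecting a valuable set of objects under several independence constraints at once is a basic task in combinatorial optimization. For example, suppose that every edge of a graph carries a set of colors from $\{1,\ldots,\alpha\}$, and that the selected edges of each color must form a forest. Agrawal, Panolan, Saurabh and Zehavi~\cite{APSZ} studied this problem, \textsc{Maximum Simultaneous Acyclic Subgraph}, together with its deletion version \textsc{Simultaneous Feedback Edge Set}. They reduced both to \parity{}, which also contains \textsc{$\alpha$-Set Packing} and the intersection of $\alpha$ matroids.

For linear matroids, \parity{} is solvable in polynomial time when $\alpha=2$~\cite{Lovasz}, and it is fixed parameter tractable in $\alpha$ and the solution size~\cite{Marx}. For $\alpha\ge3$ it is NP-hard. In this paper we ask what polynomial time can achieve when the solution is large. We study the following general form of the problem.

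\medskip
\noindent\fbox{\begin{minipage}{.96\textwidth}
\subparity\\
\textbf{Input:} A matroid given by an independence oracle, a partition $E$ of its ground set into blocks of size $\alpha$, and a monotone submodular function $f:2^E\to\mathbb{Q}_{\ge0}$ given by a value oracle.\\
\textbf{Task:} Maximize $f(A)$ over all $A\subseteq E$ such that the union of the blocks in $A$ is independent.
\end{minipage}}
\medskip

Fisher, Nemhauser and Wolsey~\cite{FNW} showed that the greedy algorithm has ratio $\alpha+1$ for the intersection of $\alpha$ matroids. For parity with $f(A)=|A|$, Lee, Sviridenko and Vondr\'ak~\cite{LSV} obtained $\alpha/2+\eps$ by local search. After progress in~\cite{ST1,FW}, Singer and Thiery~\cite{ST2} reached $\alpha/2+o(\alpha)$ for linear and monotone submodular objectives. On the negative side, Lee, Svensson and Thiery~\cite{LST} proved hardness within about $\alpha/12$.

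Very recently, Hajiaghayi and Mittal~\cite{HM} raised the lower bound to $\alpha/(4+\eps)$. They matched it for linear objectives over $\alpha$-matchoids, a special case of parity that includes set packing and matroid intersection. Hu et al.~\cite{Hu} also obtained the constant $1/4$ for weighted set packing. A gap between $\alpha/4$ and $\alpha/2$ remained in two places. One is \parity{} itself, even without weights. The other is submodular maximization, even over the intersection of $\alpha$ matroids.

\subsection*{Our results and approach}

We close both gaps. For every $\eps>0$ there is a randomized polynomial time algorithm for \subparity{} with ratio $(1/4+\eps)\alpha$ for all $\alpha\ge\alpha_0(\eps)$ (Theorem~\ref{thm:main}). The degree of the polynomial depends only on $\eps$. Both this degree and $\alpha_0$ are very large, and we claim no improvement for small $\alpha$.

In set packing, infeasibility is described by a known conflict graph. In a general matroid there is no such graph, and the spans of two blocks may be dependent without having a point in common. In Section~\ref{sec:exchange} we show that a substitute exists. Every block $o$ of an optimal solution has a \emph{conflict set} $C_o$, and these sets are on average about as small as in set packing. A well spread random process that avoids $C_o$ rarely makes $o$ unusable, even if it adaptively adds correlated groups of blocks.

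The conflict sets depend on the unknown optimum. In Section~\ref{sec:learn} we show how to learn a part of $C_o$ from a process that fails. In Section~\ref{sec:round} we round a fractional solution whose blocks are labeled with guessed conflict sets. The rounding either finds a good solution or fails in a way from which we can learn. Section~\ref{sec:algo} combines these parts, and Section~\ref{sec:tight} states the resulting tight bounds.

Three ideas come from~\cite{HM}. These are adding small groups with overlapping neighborhoods, finding them by a descent in which $1/4$ arises from the inequality of arithmetic and geometric means, and contracting an auxiliary set to remove dependencies of higher order. Our conflicts are directed, and we replace their quadratic potential by one of Caro--Wei type. We use no result of~\cite{HM} except the lower bounds.

\section{Preliminaries}\label{sec:prelim}

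We write $[k]=\{1,\ldots,k\}$, $a_+=\max(a,0)$ and $n=|E|$. For a set function $F$ let $F(X\mid Y)=F(X\cup Y)-F(Y)$. For a vector $y$ let $y(X)=\sum_{e\in X}y_e$.

\subsection{Matroids}

For $X\subseteq E$, let $r(X)$ be the rank of the union of the blocks in $X$. We discard dependent blocks. A set $X$ is \emph{feasible} if $r(X)=\alpha|X|$. The \emph{deficiency} of a multiset $X$ over $Y$ is
\[
g(X\mid Y)=\alpha|X|-r(X\mid Y),\qquad g(X)=g(X\mid\emptyset).
\]
It is a nonnegative integer and is nondecreasing in both arguments. With $+$ denoting the sum of multisets,
\begin{equation}\label{eq:g}
\begin{split}
g(X+X'\mid Y)&=g(X\mid Y)+g(X'\mid Y\cup X)\ \ge\ g(X\mid Y)+g(X'\mid Y),\\
g(X\mid Y)&\le g(X)+r(Y).
\end{split}
\end{equation}

\paragraph{Bounded instances.}
Until Section~\ref{sec:general} we work with \emph{$b$-bounded instances}. Here every block has an integer weight $w_e\in[b]$, $f(\emptyset)=0$, and $f(\{e\})\le w_e$. We compete with a feasible set $O$ satisfying $f(O)=w(O)$. We put $N=|O|$ and $W=w(O)$, and assume $N\ge\alpha^2$. The \emph{norm} of a multiset $Y$ is $\|Y\|=\alpha|Y|/N$, so $r(Y)\le N\|Y\|$.

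A \emph{constant} depends only on $\eps$ and $b$. We assume that $\eps$ is small and that $\alpha$ is sufficiently large in terms of all constants. The notation $o(1)$ refers to $\alpha\to\infty$ and is uniform over instances. The notation $\OO(\cdot)$ hides absolute factors, and $\OO_*(\cdot)$ hides constants.

\subsection{Random processes}

In Sections~\ref{sec:exchange} to~\ref{sec:round} we fix a vector $x$ in the polytope
\[
\cP=\Big\{x\in[0,1]^E: x(E)\le N,\ \textstyle\sum_e w_ex_e=W\Big\}.
\]
We put $\mu(e)=w_ex_e/\alpha$, so that $\mu(E)=W/\alpha\le bN/\alpha$. A \emph{draw} is a random block with distribution $\mu/\mu(E)$. Let $q=\lfloor\alpha^{1/4}\rfloor$, let $R^\sharp$ consist of $q\lceil N/\alpha\rceil$ independent draws, and let
\[
E_0=\{e\in E:\E\,g(e\mid R^\sharp)\le\sqrt\alpha\}.
\]
A \emph{sample} consists of independent draws, where draws outside $E_0$ are ignored. A random multiset $X$ is \emph{light} if $\E\,g(X\mid Y)\le N(1+\|Y\|)/q$ for every fixed $Y$.

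\begin{lemma}\label{lem:light}
If the sum of $q$ independent copies of $X$ has expected deficiency at most $N$, then $X$ is light. A sample of at most $\lceil N/\alpha\rceil$ draws is light.
\end{lemma}
\begin{proof}
By~\eqref{eq:g}, $q\,\E\,g(X\mid Y)\le N+r(Y)$. For the second statement, expose the draws of $q$ copies one at a time. Each adds at most $\sqrt\alpha$ to the expected deficiency, and $q\lceil N/\alpha\rceil\sqrt\alpha\le N$.
\end{proof}

\paragraph{Phases.}
Let $K,J,Q,L^*$ be constants. A \emph{phase} is specified by an integer $i_0\ge0$ with $L=2^{i_0+J+1}\le L^*$, and a list of \emph{bundles}. A bundle $B$ is a set of $L$ blocks from $E_0$ and comes with a probability $p_B\le1/2$. The phase makes three independent random choices.
\begin{itemize}
\item Each bundle $B$ is selected independently with probability $p_B$. The sum $\Pi$ of the selected bundles is the \emph{pool}.
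\item Each bundle is independently put in a uniformly random order. The $j$th blocks of the selected bundles form the $j$th \emph{layer}.
\item A length $\ell$ is chosen. It equals $2^i$ with probability $2^{-i}/J$ for each $i_0<i\le i_0+J$, and it is $0$ otherwise. Thus $\E\,\ell=1$.
\end{itemize}
The first $\ell$ blocks of a bundle form its \emph{group}. The \emph{outcome} $X$ of the phase is the union of the groups of the selected bundles, that is, of the first $\ell$ layers. We require of every phase that
\begin{equation}\label{eq:phase}
\Pi\text{ is light}\qquad\text{and}\qquad \sum_{B\ni e}p_B/L\le K\mu(e)/Q\quad\text{for all }e\in E.
\end{equation}
A \emph{process} performs $Q$ phases. The specification of each phase may depend on the \emph{history}, which is the sequence of earlier outcomes. Lists may be empty. We write $S$ for the union of all outcomes. By~\eqref{eq:phase},
\begin{equation}\label{eq:spread}
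\Pr[e\in X]\le K\mu(e)/Q,\qquad \E\|\Pi\|\le LKb/Q,\qquad \E\|S\|\le Kb,
\end{equation}
where the first two bounds hold given any history.

\paragraph{Estimates.}
We often need the expectation of a polynomially bounded, efficiently samplable quantity, as a function of an argument of polynomial length. We then draw polynomially many random seeds once, and use the empirical mean over these seeds for every argument. By Hoeffding's inequality and a union bound, all these estimates have any prescribed inverse polynomial accuracy, except with exponentially small probability. We ignore this exception. Once the seeds are fixed, the estimate is a deterministic function computable in polynomial time.

\section{An Exchange Theorem for \parity}\label{sec:exchange}

In this section we construct the conflict sets. Nothing defined here is computed by the algorithm.

\subsection{Measuring the damage to an optimal block}

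Let $\rho$ be the largest integer with $\rho(2\rho)^\rho\le q$, so $\rho\to\infty$ with $\alpha$. Choose $j\in[\rho]$ uniformly and put $m=(2\rho)^j$. Assign the blocks of $O$ independently and uniformly to $m$ \emph{classes}, and let $A(o)$ be the class of $o$. Independently, put each block of $O$ into a set $H$ with probability $1/(\rho m)$. Let $\omega$ denote all these choices. For $o\in O\setminus H$ define
\[
\varphi_o(Y)=g\big(o\mid Y\cup H\cup(A(o)\setminus\{o\})\big),\qquad \varphi^-_o(Y)=g(o\mid Y\cup H).
\]
For $o\in H$ both functions are zero. The function $\varphi_o$ is nondecreasing and integral, and $\varphi_o(\emptyset)=0$. By~\eqref{eq:g}, for any subset $P$ of one class with $P\cap H=\emptyset$,
\begin{equation}\label{eq:sandwich}
\sum_{o\in P}\varphi^-_o(Y)\le g(P\mid Y\cup H)\le\sum_{o\in P}\varphi_o(Y).
\end{equation}
In this section $o$ is uniform in $O$. Probabilities include the choice of $(\omega,o)$, and all samples and processes are independent of this choice. We write $\varphi=\varphi_o$ and $\Delta_Y(X)=\varphi(Y\cup X)-\varphi(Y)$. The next lemma says that $\varphi$ is almost supermodular.

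\begin{lemma}\label{lem:super}
For fixed $X,Y,Y'$ we have $\E\,\varphi(Y)\le(1+2/\rho)\|Y\|$ and
\[
\E\big(\Delta_Y(X)-\Delta_{Y\cup Y'}(X)\big)_+\le\frac{q\,g(X\mid Y\cup Y')}{\rho N}+\frac{5\|X\cup Y\cup Y'\|}{\rho}.
\]
\end{lemma}
\begin{proof}
Let $D(p)=\E\,g(o\mid Y\cup O_p)$, where $O_p$ contains each block of $O\setminus\{o\}$ independently with probability $p$. The function $D$ is nondecreasing. Ordering $O$ at random and using~\eqref{eq:g} gives $\int_0^1D(p)\,dp=g(O\mid Y)/N\le\|Y\|$. Hence $D(1/\rho)\le(1+2/\rho)\|Y\|$. The set $H\cup A(o)$ contains each block other than $o$ with probability at most $2/m\le1/\rho$, which proves the first claim. Given $j$, the expectation of $\varphi(Y)-\varphi^-(Y)$ is at most $D(2/(2\rho)^j)-D(2/(2\rho)^{j+1})$. These terms telescope, so
\begin{equation}\label{eq:gap}
\E[\varphi(Y)-\varphi^-(Y)]\le2\|Y\|/\rho.
\end{equation}

Fix $\omega$ and a class. Let $P$ consist of the blocks of this class for which $\Delta_Y(X)>\Delta_{Y\cup Y'}(X)$. Put $G(\cdot)=g(P\mid\cdot\cup H)$ and $Z=X\cup Y\cup Y'$. Submodularity of $r(\cdot\cup P\cup H)$ and~\eqref{eq:g} give
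\begin{align*}
G(X\mid Y)-G(X\mid Y\cup Y')&\le r(X\mid Y\cup H)-r(X\mid Y\cup Y'\cup H)\\
&\le g(X\mid Y\cup Y'\cup H)\le g(X\mid Y\cup Y')+g(H\mid Z).
\end{align*}
By~\eqref{eq:sandwich}, the sum of $\Delta_Y(X)-\Delta_{Y\cup Y'}(X)$ over $o\in P$ exceeds the left side by at most the sum over $o\in P$ of $(\varphi_o-\varphi_o^-)(Y\cup X)+(\varphi_o-\varphi_o^-)(Y\cup Y')$.

Given $j$, the set $H$ is distributed as one part of a random partition of $O$ into $\rho m$ parts. So~\eqref{eq:g} gives $\E[g(H\mid Z)\mid j]\le r(Z)/(\rho m)$. Now sum over the $m\le q/\rho$ classes, divide by $N$, and apply~\eqref{eq:gap}.
\end{proof}

If $X$ is light, the bound in Lemma~\ref{lem:super} has expectation at most $6(1+\|Y\cup Y'\|+\E\|X\|)/\rho$. Since $\varphi$ is integral, this also bounds $\Pr[\Delta_Y(X)>\Delta_{Y\cup Y'}(X)]$.

\begin{lemma}\label{lem:mean}
If $X$ is light and $Y$ is fixed, then $\E\,\Delta_Y(X)\le\E\|X\|+o(1)(1+\|Y\|+\E\|X\|)$.
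\end{lemma}
\begin{proof}
Add $k=\lceil\sqrt\rho\rceil$ independent copies of $X$ to $Y$, one after another. Lemma~\ref{lem:super} gives
\[
k\,\E\,\Delta_Y(X)\le(1+2/\rho)(\|Y\|+k\,\E\|X\|)+6k(1+\|Y\|+k\,\E\|X\|)/\rho.
\]
Divide by $k$.
\end{proof}

\subsection{Single layers}

We need a sparse statement in the spirit of the theorem of Friedgut, Kalai and Naor~\cite{FKN}.

\begin{lemma}\label{lem:or}
Let $s_1,\ldots,s_k$ be independent and identically distributed on a finite set, with $k$ even. Let $u$ and $u'$ be symmetric $\{0,1\}$-valued functions of $k$ and $k/2$ variables, respectively. Put $p=\E\,u$ and
\[
\xi=\Pr[u(s_1,\ldots,s_k)\ne u'(s_1,\ldots,s_{k/2})+u'(s_{k/2+1},\ldots,s_k)].
\]
There is a set $C$ with $k\Pr[s_1\in C]\le100p$ such that, except with probability $\OO(\xi+p^2)$, we have $u=1$ if and only if some $s_i$ lies in $C$.
\end{lemma}
\begin{proof}
Consider the orthogonal (Efron--Stein) decomposition $u=\sum_{I\subseteq[k]}u_I$; see~\cite[Chapter~8]{ODonnell}. For any partition of $[k]$ into two halves, the sets $I$ that meet both halves satisfy $\sum_I\E\,u_I^2\le4\xi$. A random such partition splits a given set of size at least two with probability at least $1/2$. Hence there is a function $a$ with
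\[
\E\,a(s_1)=0,\qquad k\,\E\,a(s_1)^2\le p,\qquad \E\Big(u-p-\sum_ia(s_i)\Big)^2\le8\xi.
\]
Let $C=\{s:a(s)\ge1/10\}$. Then $k\Pr[s_1\in C]\le100p$. We may assume $p\le1/100$. Except with probability $\OO(\xi)$ we then have $|u-\sum_ia(s_i)|\le1/40$. Suppose that this inequality holds.

If $u=0$ and $s_i\in C$, then $\sum_{j\ne i}a(s_j)\le-1/20$. By independence and Chebyshev's inequality, this happens for some $i$ with probability $\OO(p^2)$.

If $u=1$ and no $s_i$ lies in $C$, then the partial sums of the $a(s_i)$ reach $0.4$, and they are below $0.5$ when they first do so. The remaining terms sum to at least $0.4$. By Kolmogorov's inequality and independence, this has probability $\OO(p^2)$.
\end{proof}

\begin{lemma}\label{lem:layer}
Let $\delta\in(0,1)$ and $t$ be constants, and let $Q\ge4Kb$. There are a fixed set $Z$ with $\|Z\|=\OO_*(1)$ and sets $C=C(\omega,o)\subseteq E$ with $\E\,\mu(C)\le(1+\delta)W/N$ such that the following holds. For every fixed $Y$ with $\|Y\|\le t$ and every layer $X$ of any phase,
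\[
\Pr[X\cap C=\emptyset\text{ and }\Delta_{Z\cup Y}(X)>0]\le\delta.
\]
\end{lemma}
\begin{proof}
Put $a=4/\delta$, and let $\tau>0$ be sufficiently small in terms of $\delta$. Let $R$ be a sample of $k$ draws, where $k$ is even and $\alpha k/N=\tau+o(1)$. Let $R'$ and $R''$ be its two halves.

\emph{Choice of $Z$.} Define $\psi(Z)=\Pr[\Delta_Z(R)>0]+\Pr[\Delta_Z(R')>0]$. Start from $Z=\emptyset$. While some set of norm at most $t+2$ increases $\psi$ by more than $\tau^2$, add it to $Z$. This ends with $\|Z\|\le2(t+2)/\tau^2$.

Let $\|Y\|\le t+2$ and $X\in\{R,R'\}$. Lemma~\ref{lem:super} gives $\Pr[\Delta_Z(X)>0=\Delta_{Z\cup Y}(X)]=o(1)$. By the choice of $Z$, it follows that
\begin{equation}\label{eq:stable}
\Pr[\Delta_{Z\cup Y}(X)>0=\Delta_Z(X)]\le2\tau^2.
\end{equation}

\emph{Choice of $C$.} Fix $(\omega,o)$, let $u(X)$ be the indicator of $\Delta_Z(X)>0$, and let $p=\Pr_R[u(R)=1]$. Lemma~\ref{lem:mean} gives $\E\,p\le\tau+o(1)$. Call $(\omega,o)$ \emph{regular} if $p\le a\tau$. This fails with probability at most $\delta/3$, and then we put $C=\emptyset$. For a regular pair, take $C$ from Lemma~\ref{lem:or}, applied to $u(R)$ and $u(R')$. Since $u$ is monotone, this set contains no ignored draw.

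If $u(R)\ne u(R')+u(R'')$, then either $u(R')=u(R'')=1$ or $\Delta_{Z\cup R''}(R')>0=\Delta_Z(R')$. The first event has conditional probability at most $p^2$, and the second is bounded by~\eqref{eq:stable}. Therefore
\begin{equation}\label{eq:or}
\Pr\big[(\omega,o)\text{ is regular and }u(R)\ne\mathbf{1}[R\cap C\ne\emptyset]\big]=\OO(a^2\tau^2).
\end{equation}
Let $\beta=k\mu(C)/\mu(E)\le100a\tau$. We have $\beta-\beta^2\le\Pr_R[R\cap C\ne\emptyset]$, so $\E\,\beta\le\tau+\OO(a^2\tau^2)$. Since $\mu(C)=\beta W/(\alpha k)$, this proves the bound on $\E\,\mu(C)$.

\emph{Layers.} Let $R^*$ be the union of $\lceil1/\tau\rceil$ independent copies of $R$, so $\|R^*\|\le2$. Add the copies to $Z\cup Y$ one at a time. By~\eqref{eq:stable} and~\eqref{eq:or},
\[
\Pr[(\omega,o)\text{ is regular},\ R^*\cap C=\emptyset,\ \Delta_{Z\cup Y}(R^*)>0]=\OO(a^2\tau).
\]
Given a regular pair, $R^*$ avoids $C$ with probability at least $e^{-300a}$. Redraw every draw that lies in $C$ until it does not. The result contains $R^*\setminus C$ and is distributed as $R^*$ conditioned on avoiding $C$. Hence
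\[
\Pr[\Delta_{Z\cup Y}(R^*\setminus C)>0]\le\delta/3+\OO(e^{300a}a^2\tau)\le2\delta/3.
\]

It remains to couple the layer $X$ with $R^*$. Since $1-e^{-2p_B}\ge p_B$, the contribution of a bundle $B$ to $X$ can be embedded in a Poisson process with intensity $2p_B/L$ on each block of $B$. By~\eqref{eq:phase}, $X$ can then be embedded in a Poisson process with intensity $2K\mu/Q$. This consists of a Poisson number of draws with mean at most $N/(2\alpha)$, while $R^*$ has at least $(1-o(1))N/\alpha$ draws. So we can ensure $X\subseteq R^*$ with probability $1-o(1)$, and the lemma follows.
\end{proof}

\subsection{Groups}

Several layers may cause damage together although none of them does so alone. The random length of a phase makes this rare.

\begin{lemma}\label{lem:scale}
Let $F$ be a nondecreasing, integral, supermodular function on subsets of $[L]$ with $F(\emptyset)=0$. Choose $\ell$ as in a phase, and let $I$ be a uniformly random $\ell$-subset of $[L]$. Then
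\[
\Pr\big[F(I)>0\text{ and }F(\{i\})=0\text{ for all }i\in I\big]\le\frac{6+4\ln J}{J}\cdot\frac{F([L])}{L}.
\]
\end{lemma}
\begin{proof}
Choose $s\in[L]$ uniformly, order the other elements at random, and let $Y_j$ be the set of the first $j$ of them. Expected marginal values increase along a random order, so $d:=\E\,F(s\mid Y_{L/2})\le2F([L])/L$. Let $\cA_j$ be the event that $F(\{s\})=F(Y_j)=0<F(Y_j\cup\{s\})$.

By considering the first element of $I$, in random order, that makes $F$ positive, we bound the probability in the lemma by
\[
\frac1J\sum_{1\le j<L/2}a_j\Pr[\cA_j],\qquad\text{where }a_j=\sum_{i_0<i\le i_0+J,\ 2^i>j}2^{-i}.
\]
Note that $a_j\le2/j$ and $\sum_ja_j\le J$. Let $T$ be the least $j$ with $F(Y_j\cup\{s\})>0$. We split $\cA_j$ according to whether $j<JT$.

If some $\cA_j$ with $j<L/2$ occurs, then $F(s\mid Y_{L/2})\ge1$, which has probability at most $d$. Also $\sum_{T\le j<JT}a_j\le2+2\ln J$. So the case $j<JT$ contributes at most $(2+2\ln J)d$ to the sum.

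For the other case, take $J$ disjoint segments of $Y_j$ of length $\lfloor j/J\rfloor$, the first being $Y_{\lfloor j/J\rfloor}$. On $\cA_j$, supermodularity shows that at most $F(Y_j\cup\{s\})=F(s\mid Y_j)$ of the segments $Y$ have $F(Y\cup\{s\})>0$. If $j\ge JT$, then the first segment is one of them. By symmetry, $\Pr[\cA_j\text{ and }j\ge JT]\le d/J$. This case contributes at most $d$ to the sum.
\end{proof}

We can now prove the exchange theorem. Its conflict sets do not depend on the process.

\begin{theorem}\label{thm:exchange}
Let $\delta\in(0,1)$, let $J$ be sufficiently large in terms of $\delta,K,b$, and let $Q\ge4Kb$. There are sets $C_o=C(\omega,o)$ with $\E\sum_{o\in O}\mu(C_o)\le(1+\delta)W$ such that every process satisfies
\[
\Pr[S\cap C_o=\emptyset\text{ and }\varphi_o(S)>0]\le\delta.
\]
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:layer} with $t=4Kb/\delta$ and with $\delta/(4QL^*)$ in place of $\delta$. By~\eqref{eq:spread}, $\Pr[\|S\|>t]\le\delta/4$.

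Condition on a history whose union $Y$ has norm at most $t$. Let $X_1,\ldots,X_L$ be the layers of the next phase, and put $F(I)=\Delta_{Z\cup Y}(\bigcup_{i\in I}X_i)$. The deficiency of a layer over $Z\cup Y$ and any other layers is at most $g(\Pi\mid Z\cup Y)$, and $\Pi$ is light. Supermodularity of $F$ consists of a constant number of inequalities, so by Lemma~\ref{lem:super} it holds with probability $1-o(1)$. Lemma~\ref{lem:mean} gives $\E\,F([L])\le LKb/Q+o(1)$. Except with probability $\delta/(4Q)$, every layer $X_i$ that avoids $C_o$ has $F(\{i\})=0$.

The law of $F$ is invariant under permutations of $[L]$, and $\ell$ is independent of $F$. So Lemma~\ref{lem:scale} shows that the outcome $X$ satisfies
\[
\Pr[X\cap C_o=\emptyset\text{ and }\Delta_{Z\cup Y}(X)>0]\le\frac{\delta}{4Q}+\frac{6+4\ln J}{J}\cdot\frac{Kb}{Q}+o(1)\le\frac{\delta}{2Q}.
\]
Summing over the phases gives $\Pr[S\cap C_o=\emptyset\text{ and }\Delta_Z(S)>0]\le3\delta/4$.

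Finally, \eqref{eq:g} and the lightness of the pools give $\E\,g(S\mid Z)=\OO_*(N/q)$. By Lemma~\ref{lem:super}, $\varphi(S)=\Delta_\emptyset(S)\le\Delta_Z(S)$ with probability $1-o(1)$.
\end{proof}

\section{Learning the Conflict Sets}\label{sec:learn}

Let $\gamma\in(0,1)$ and $K,M\ge1$ be constants. We are given a process that can be simulated in polynomial time, a set $\Lambda\subseteq E$, and an event $\cB$ that implies $S\cap\Lambda=\emptyset$. The event can be decided in polynomial time from the complete history. We are promised that an unknown set $C$ satisfies
\begin{equation}\label{eq:promise}
\mu(C)\le M,\qquad\Pr[\cB]\ge\gamma,\qquad\Pr[\cB\text{ and }S\cap C=\emptyset]\le\delta_0.
\end{equation}
We want to find a part of $C\setminus\Lambda$.

Let $\kappa>0$ be sufficiently small in terms of $\eps,\gamma,K,M$, and put
\[
c_2=KM+\frac{(KM)^2}{2\kappa^2},\qquad\lambda=\frac{2(c_2+1)}{\gamma},\qquad\delta_0=\frac{e^{-\lambda}}2.
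\]
We assume that $J\ge\kappa^{-2}$ and that $Q$ is sufficiently large in terms of $\lambda$. It is important that $\delta_0$ depends on neither $J$ nor $Q$.

For a history $h$, let $V(h)$ be an estimate of $\Pr[\cB\mid h]$, rounded down to a multiple of $Q^{-2}$, with total error at most $2Q^{-2}$. It is the indicator of $\cB$ on complete histories, and it is zero on histories that meet $\Lambda$. We say that the next outcome $X$ \emph{hits} if $X\cap C\ne\emptyset$. Given any history, this has probability at most $KM/Q$. A pair $(h,\theta)$, where $h$ is an incomplete history and $\theta\in[0,1]$ is a multiple of $Q^{-2}$, is \emph{informative} if
\[
\Pr[V(hX)>\theta\mid h]\ge\frac{\gamma}{2Q}\qquad\text{and}\qquad\Pr[V(hX)>\theta\text{ and no hit}\mid h]\le\frac{\kappa^2}{Q}.
\]

\begin{lemma}\label{lem:informative}
With probability at least $\delta_0$, the process passes through a history that belongs to an informative pair.
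\end{lemma}
\begin{proof}
Condition on an incomplete history $h$ that belongs to no informative pair. Let $\theta$ be the largest value with $\Pr[V(hX)\ge\theta\text{ and no hit}]\ge\kappa^2/Q$. Then $\Pr[V(hX)>\theta]<\gamma/(2Q)$. Put $d=(\theta-V(h))_+$ and $Y=V(hX)-V(h)$. We have $\E\,Y\ge-4Q^{-2}$ and $\E[Y\mathbf 1_{\rm hit}]\le(KMd+\gamma/2)/Q$.

We use the inequality $e^{\lambda Y}\ge1+\lambda Y+\frac12\lambda^2d^2\,\mathbf 1[V(hX)\ge\theta]$ and then minimize over $\lambda d$. This gives
\begin{align*}
\E[e^{\lambda Y}\mathbf 1_{\text{no hit}}]&\ge1-\frac1Q\Big(KM+KM\lambda d+\frac{\lambda\gamma}2-\frac{\kappa^2\lambda^2d^2}2\Big)-\frac{4\lambda}{Q^2}\\
&\ge1-\frac{c_2+\lambda\gamma/2}{Q}-\frac{4\lambda}{Q^2}.
\end{align*}

Stop the process at the first hit, at the first history of an informative pair, or at its end. Let $\Psi=0$ if there was a hit, and let $\Psi=e^{\lambda V(h)}$ for the final history $h$ otherwise. For large $Q$,
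\[
\E\,\Psi\ge e^{\lambda(\gamma-2Q^{-2})}\Big(1-\frac{c_2+\lambda\gamma/2}{Q}-\frac{4\lambda}{Q^2}\Big)^Q\ge2,
\]
since the middle expression tends to $e$. We always have $\Psi\le e^\lambda$. Moreover $\Psi\le1$ unless we reach an informative pair or $\cB$ occurs without a hit. So these two events have total probability at least $e^{-\lambda}=2\delta_0$. Now apply~\eqref{eq:promise}.
\end{proof}

\begin{lemma}\label{lem:extract}
Put $c_1=\gamma/(4K)$. From an informative pair we can compute in polynomial time a set $T$ with
\begin{equation}\label{eq:progress}
\mu\big((T\cap C)\setminus\Lambda\big)\ge c_1\qquad\text{and}\qquad\mu(T\setminus C)\le\eps c_1/M.
\end{equation}
\end{lemma}
\begin{proof}
Condition on $h$, and let $\cA$ be the event $V(hX)>\theta$. Reveal first the selected bundles and $\ell$, and then the blocks of their groups one at a time. At every moment, estimate the conditional probability of $\cA$ within $\kappa$. The \emph{alarm} sounds at the first moment when the estimate is at least $3\kappa$. If $\cA$ occurs, then the alarm sounds. Define
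\[
s(e)=\Pr[\cA\text{ occurs and the alarm sounds upon revealing }e].
\]
Then $s(e)\le K\mu(e)/Q$, and $s(e)=0$ for $e\in\Lambda$. We show that on $\cA$ the alarm usually sounds exactly at the first revealed block of $C$. There are three exceptions.

First, call the phase \emph{dense} if $\ell|\Pi\cap C|/L>\kappa$, counting multiplicities. The powers $2^{-i}$ below a number $a$ sum to at most $2a$. So the phase is dense with probability at most $2\,\E|\Pi\cap C|/(J\kappa L)\le2KM\kappa/Q$.

Second, suppose that the phase is not dense and that the alarm sounds while no block of $C$ has been revealed. At that moment $\cA$ has conditional probability at least $2\kappa$, and a hit has conditional probability at most $\kappa$. So $\cA$ occurs without a hit with conditional probability at least $\kappa$. This case therefore has probability at most $\kappa/Q$.

Third, suppose that the alarm has not sounded after the first block of $C$ is revealed. At that moment $\cA$ has conditional probability at most $4\kappa$. This case occurs together with $\cA$ with probability at most $4KM\kappa/Q$.

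It follows that $Qs(E\setminus C)\le7KM\kappa$ and $Qs(C)\ge\gamma/2-7KM\kappa$. Compute estimates $\hat s(e)$ within $\kappa/(nQ)$, and put
\[
T=\{e\notin\Lambda:Q\hat s(e)>\gamma\mu(e)/(8M)\}.
\]
Then $\mu(T\setminus C)\le64KM^2\kappa/\gamma$. Also $Qs(C\setminus T)\le\gamma/8+\kappa$, and hence $K\mu(T\cap C)\ge3\gamma/8-8KM\kappa$. For small $\kappa$ this gives~\eqref{eq:progress}.
\end{proof}

The procedure \textsf{Guess} runs the process once, picks one of its $Q$ incomplete histories and one value of $\theta$ uniformly at random, and computes $T$ as in Lemma~\ref{lem:extract}. The two lemmas give the following theorem.

\begin{theorem}\label{thm:learn}
\textsf{Guess} runs in polynomial time. For every set $C$ satisfying~\eqref{eq:promise}, its output satisfies~\eqref{eq:progress} with probability at least $c_0=\delta_0/(2Q^3)$.
\end{theorem}

\section{Rounding with Guessed Conflict Sets}\label{sec:round}

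Put $M_0=b/\eps$. A \emph{population} is a finite family $\cV$ of members $v=(e_v,\Lambda_v)$, where $e_v\in E$ and $\Lambda_v\subseteq E$, with masses $z_v>0$. We require $\sum_{v:e_v=e}z_v\le x_e/\alpha$ for every block $e$, and $\mu(\Lambda_v)\le M_0$ for every member $v$. The \emph{label} $\Lambda_v$ is a guess for the conflict set of $e_v$.

For $X\subseteq E$ let $\Gamma(X)=\{v:\Lambda_v\cap X\ne\emptyset\}$. We apply $\Gamma$ and $w$ to members through their blocks. A member \emph{survives} as long as no outcome meets its label. We use the following constants, where $h$ now denotes the least integer with $\sigma_h<\eps/b$:
\begin{gather*}
c=2/\eps^2,\qquad\sigma_j=2(cM_0+1)(1-\eps)^j,\qquad\eta_j=\tfrac12(\eps^2/b)^{j+1},\qquad K_j=(cM_0)^j,\\
\zeta=\eps/\sigma_0,\qquad t_0=8b/(\eps^2\eta_h),\qquad K=t_0cK_h,\qquad\gamma_0=\eta_h/(4cK_h).
\end{gather*}
None of them depends on $J$ or $Q$.

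\subsection{The potential}

We maintain a vector $0\le y\le cz$ supported on the survivors. For every member $v'$,
\begin{equation}\label{eq:in}
y(\{v:e_v\in\Lambda_{v'}\})\le cM_0.
\end{equation}
For $U\subseteq\cV$ put $d_v(U)=y(\Gamma(v)\setminus U)+\eps$, and define
\[
\Phi(y)=\sum_{v\in\cV}w_vy_v\left(\frac1{d_v(\emptyset)+\eps y_v/z_v}-\eps\right).
\]
Note that $\Phi(y)\le W/(\eps\alpha)$ and $\Phi(y)\le b\,y(\cV)/\eps$. We call $y$ \emph{stable} if $\partial\Phi/\partial y_v\le\zeta$ for every survivor $v$.

\begin{lemma}\label{lem:potential}
In polynomial time we can make $y$ stable, keeping $y\le cz$ and not decreasing $\Phi$. If $y$ is stable, then setting it to zero on a set $U$ decreases $\Phi$ by at most
\[
\sum_{v\in U}y_v\Big(\zeta+\frac{w_v}{4d_v(U)}\Big).
\]
\end{lemma}
\begin{proof}
While a survivor $v$ violates stability, increase $y_v/z_v$ by $\zeta\eps^2/(4b)$. The terms of the other members are convex in $y_v$. The $y_v$-derivative of the term of $v$ falls by at most $4b/\eps^2$ per unit of $y_v/z_v$. So the step does not decrease $\Phi$. A positive derivative requires $y_v/z_v<\eps^{-2}$, which bounds both $y$ and the number of steps.

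For the second claim, multiply $y$ on $U$ by $t\in[0,1]$. For $v\in U$ write $d_v=d_v(U)$ and $a_v=y(\Gamma(v)\cap U)+\eps y_v/z_v$. The potential becomes
\[
\sum_{v\in U}\frac{w_vy_vt}{a_vt+d_v}+\psi(t),
\]
where $\psi$ is convex. By stability, the derivative of this expression at $t=1$ is at most $\zeta y(U)$. Hence
\[
\psi(1)-\psi(0)\le\psi'(1)\le\zeta y(U)-\sum_{v\in U}\frac{w_vy_vd_v}{(a_v+d_v)^2}.
\]
The decrease of $\Phi$ is therefore at most $\zeta y(U)+\sum_{v\in U}w_vy_va_v/(a_v+d_v)^2$. Finally, $(a_v+d_v)^2\ge4a_vd_v$.
\end{proof}

\subsection{The procedure}

A set $B$ of blocks is \emph{free from} $Y$ if $g(B\mid Y)=0$ and $f(P\mid Y)\ge(1-\eps)w(P)$ for all $P\subseteq B$. This property is preserved when $Y$ shrinks.

We build the list of a phase one bundle at a time. Let $Y$ be the union of the earlier outcomes. Let $\Pi$ be the random pool of the bundles listed so far, and let $\Pi^\sharp$ be the sum of $q$ independent copies of $\Pi$. We test a new bundle $B$ by estimating the left sides of
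\begin{equation}\label{eq:admissible}
\Pr[B\text{ is not free from }Y\cup\Pi]\le\eps,\qquad\E\,g(B\mid R^\sharp\cup\Pi^\sharp)\le\sqrt\alpha.
\end{equation}
The test accepts $B$ only if~\eqref{eq:admissible} holds, and it accepts whenever~\eqref{eq:admissible} holds with both right sides halved. Accepted bundles are called \emph{admissible}.

The procedure \textsf{Round} starts with $y=z$ and performs at most $Q$ phases. Before each phase it makes $y$ stable, and it stops if $\Phi(y)\le\eps N/\alpha$. After a phase with outcome $X$ it sets $y$ to zero on $\Gamma(X)$. Each phase is found by a descent through levels $j=0,1,\ldots,h-1$.

Put $u_0=0$. Let $i_j$ be the least nonnegative integer with $\eps2^{i_j}\ge u_j$, and put $L_j=2^{i_j+J+1}$ and $u_{j+1}=\sigma_0bL_j$. Level $j$ uses bundles of size $L_j$, so its nonempty groups have more than $u_j/\eps$ blocks. Let $L^*=\max_{j<h}L_j$.

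The input of level $j$ is a family of pairs $(U,F)$ of sets of members. Each pair has a coefficient $a_{U,F}\ge0$, and the following conditions hold.
\begin{itemize}
\item[(L1)] $y(U)\le u_j$, and every $v\in F$ is a survivor with $d_v(U)\le\sigma_jw_v$.
\item[(L2)] $\sum a_{U,F}\,y(F)\ge\eta_jN/\alpha$.
\item[(L3)] $\sum a_{U,F}\le K_jN/\alpha$, and $\sum_{F\ni v}a_{U,F}\le K_j$ for every member $v$.
\end{itemize}
Level $0$ has a single pair with coefficient $1$. In it $U=\emptyset$, and $F$ consists of the survivors with $d_v(\emptyset)\le\sigma_0$. By~\eqref{eq:in}, $\sum_vy_vd_v(\emptyset)\le(cM_0+\eps)y(\cV)$. So $y(F)\ge y(\cV)/2\ge\eta_0N/\alpha$, as required.

\paragraph{Packing.}
Each level starts with an empty list and treats its pairs in turn. For a pair $(U,F)$, give each $v\in F$ the budget $a_{U,F}\,y_v$. Look for $L_j$ members with positive budgets whose blocks form an admissible bundle $B$. Subtract the smallest of their budgets, say $\beta_B$, from each of them, and append $B$ with $p_B=t_0L_j\beta_B/Q$. Repeat as long as possible. The members whose budgets remain positive form the \emph{residue} of the pair.

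\paragraph{Aborting.}
If the unspent budgets of all pairs total more than $\eta_jN/(2\alpha)$, then \textsf{Round} \emph{aborts} and reports a set $D\subseteq E$. A block $e$ belongs to $D$ if the pairs whose residue has a member with block $e$ have total coefficient at least $\eta_j/(4c)$.

\paragraph{Descending.}
Otherwise, for each nonempty set $P$ of members, let
\[
\nu(P)=\sum_BL_j\beta_B\Pr[\text{the group of }B\text{ is }P],
\]
where a bundle is identified with the members that formed it. Give the coefficient $\nu(P)$ to the pair $(\Gamma(P),F_P)$, where $F_P$ consists of the survivors $v\in\Gamma(P)$ with $d_v(\Gamma(P))\le\sigma_{j+1}w_v$. If this family satisfies (L2) for level $j+1$, descend to that level. If it does not, perform the phase given by the list of level $j$. At level $h-1$ all sets $F_P$ are empty, so the descent ends.

\paragraph{Output.}
\textsf{Round} keeps the group of a selected bundle if that bundle is free from the union of the earlier outcomes and the earlier selected bundles of its phase. It outputs the union $A$ of the kept groups. Thus $A$ is feasible, and $f(A')\ge(1-\eps)w(A')$ for all $A'\subseteq A$.

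\begin{lemma}\label{lem:process}
\textsf{Round} is well defined and runs in polynomial time. Padded with empty phases, it is a process. If it aborts, the survivors $v$ with $e_v\in D$ have total mass at least $\gamma_0N/\alpha$.
\end{lemma}
\begin{proof}
Since $\E\,\ell=1$, the sum $\sum_{P\ni v}\nu(P)$ equals the total budget spent by $v$, which is at most $K_jy_v$. With~\eqref{eq:in}, this gives (L3) for level $j+1$. A nonempty group $P$ that comes from $(U,F)$ satisfies
\begin{equation}\label{eq:ratio}
y(\Gamma(P))\le y(U)+\sum_{v\in P}(d_v(U)-\eps)\le\sigma_jw(P)\le u_{j+1},
\end{equation}
which gives (L1). Every new bundle exhausts a budget, and $h$ and $L^*$ are constants. So the running time is polynomial.

Consider the list of any level, including a level that aborts. Its bundles lie in $E_0$ by~\eqref{eq:admissible}. We have $\sum_{B\ni e}p_B/L_j\le t_0K_jcx_e/(\alpha Q)\le K\mu(e)/Q$. In particular, $p_B=\OO_*(1/\alpha)$ and $\sum_Bp_B=\OO_*(N/\alpha)$. Expose $\Pi^\sharp$ in the order of the list. The first occurrence of a bundle adds at most $\sqrt\alpha$ to the expected deficiency, by~\eqref{eq:admissible}. A repeated occurrence adds at most $\alpha L_j$. Hence
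\[
\E\,g(\Pi^\sharp)\le\sum_B\big(qp_B\sqrt\alpha+(qp_B)^2\alpha L_j\big)=o(N),
\]
and the pool is light by Lemma~\ref{lem:light}.

At an abort, the members with $e_v\notin D$ hold unspent budget at most $\eta_jy(\cV)/(4c)\le\eta_jN/(4\alpha)$. Every other survivor holds at most $K_jcz_v$. This proves the last claim.
\end{proof}

The next lemma shows that the blocks of $O$ are rarely reported unless their conflict sets have been met.

\begin{lemma}\label{lem:abort}
Let $\delta$, $J$ and the sets $C_o$ be as in Theorem~\ref{thm:exchange}, and let $Q\ge4(L^*)^2Kb/(\eps\delta)$. For every population, with $\omega$ and $o$ random,
\[
\Pr[\textup{\textsf{Round} aborts},\ o\in D,\ S\cap C_o=\emptyset]\le3\delta.
\]
\end{lemma}
\begin{proof}
Consider an abort at level $j$. Let $L=L_j$, and let $\Pi$ be the random pool of the final list of that level. Fix an order of $O$, and let $O_{<o}$ be the set of blocks before $o$. Call $o\in O\setminus H$ \emph{good} if
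\begin{itemize}
\item[(a)] $\Pr_\Pi[\varphi_o(S\cup\Pi)>0]\le\eps/(4L)$,
\item[(b)] $\Pr_\Pi[f(o\mid O_{<o}\cup S\cup\Pi)<(1-\eps)w_o]\le\eps/(4L)$, and
\item[(c)] $\E\,g(o\mid O_{<o}\cup R^\sharp\cup\Pi^\sharp)\le\sqrt\alpha/(2L)$.
\end{itemize}
By~\eqref{eq:g}, \eqref{eq:sandwich} and submodularity, any $L$ good blocks of one class satisfy~\eqref{eq:admissible} with both right sides halved. They also do so for every initial part of the list. Thus a residue involves fewer than $L$ good blocks from each of the at most $q$ classes. By (L3), the number of good blocks in $D$ is $\OO_*(qN/\alpha)=o(N)$.

It remains to bound the probability that \textsf{Round} aborts, $S\cap C_o=\emptyset$, and $o$ is not good. We have $\Pr[o\in H]=o(1)$. The case $\varphi_o(S)>0$ contributes at most $\delta$, by Theorem~\ref{thm:exchange}. By Lemma~\ref{lem:mean} and Markov's inequality, the case that $\varphi_o(S)=0$ and (a) fails contributes at most $4(L^*)^2Kb/(\eps Q)+o(1)\le\delta+o(1)$.

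For every $Y$, the nonnegative numbers $w_o-f(o\mid O_{<o}\cup Y)$ sum to $f(O)-f(O\mid Y)\le f(Y)\le b|Y|$. Since $\E|S\cup\Pi|=\OO_*(N/\alpha)$, condition (b) fails with probability $o(1)$. Finally, the left sides of (c) sum to at most $\E\,r(R^\sharp\cup\Pi^\sharp)=\OO_*(qN)$. As $q=o(\sqrt\alpha)$, condition (c) fails with probability $o(1)$.
\end{proof}

\begin{theorem}\label{thm:round}
Let $Q$ be sufficiently large in terms of $\eps,b,J$. Suppose that \textsf{Round} aborts with probability at most $\eps^2$, and that
\[
\sum_vz_vw_v\ge(1-\OO(\eps))\frac W\alpha,\qquad\sum_vz_v\mu(\Lambda_v)\le(1+\OO(\eps))\frac W\alpha.
\]
Then its output satisfies $\E\,w(A)\ge(4-\OO(\eps))W/\alpha$.
\end{theorem}
\begin{proof}
We have $\sum_vz_vw_v\,z(\Gamma(v))\le\sum_vz_v\mu(\Lambda_v)$ and $\sum_vz_vw_v\le W/\alpha$. By the Cauchy--Schwarz inequality, $\Phi(z)\ge(1-\OO(\eps))W/\alpha$.

Consider a phase performed at level $j$, with outcome $X$. Its \emph{gain} is the expected total weight of the groups of its selected bundles, namely
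\[
G=\frac{t_0}Q\sum_P\nu(P)w(P)\ge\frac{t_0\eta_jN}{2\alpha Q}.
\]
We bound the expected decrease of $\Phi$ by applying Lemma~\ref{lem:potential} to $U=\Gamma(X)$.

Condition on $\ell$ and on one bundle being selected with group $P$. The other groups meet any given label with probability at most $p=L^*KM_0/Q$. By Markov's inequality, $d_v(\Gamma(X))\ge(1-\eps)d_v(\Gamma(P))$ except with probability $p/\eps$. We always have $d_v(\Gamma(X))\ge\eps$, and $pb/(4\eps^2)\le\zeta$ for large $Q$. So the expected decrease is at most
\[
\frac{t_0}Q\sum_P\nu(P)\sum_{v\in\Gamma(P)}y_v\Big(2\zeta+\frac{w_v}{4(1-\eps)d_v(\Gamma(P))}\Big).
\]

By~\eqref{eq:ratio}, the terms $2\zeta$ contribute at most $2\eps G$. A survivor in $\Gamma(P)\setminus F_P$ has $w_v/d_v(\Gamma(P))<1/\sigma_{j+1}$. By~\eqref{eq:ratio} again, these survivors contribute at most $G/(4(1-\eps)^2)$. Since we did not descend, $\sum_P\nu(P)y(F_P)<\eta_{j+1}N/\alpha$, so the sets $F_P$ contribute at most $\eps G$. Altogether, the expected decrease is at most $(1/4+\OO(\eps))G$.

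Let $G^*$ be the sum of the gains of all performed phases. If all $Q$ phases are performed, then $G^*\ge4W/(\eps^2\alpha)$. If this has probability at least $\eps^2$, then $\E\,G^*\ge4W/\alpha$. Otherwise, the final potential has expectation at most $\eps N/\alpha+2\eps^2\cdot W/(\eps\alpha)\le3\eps W/\alpha$, and so $\E\,G^*\ge(4-\OO(\eps))W/\alpha$. Finally, \eqref{eq:admissible} gives $\E\,w(A)\ge(1-\eps)\E\,G^*$.
\end{proof}

\section{Algorithm for \subparity}\label{sec:algo}

\subsection{Bounded instances}

We first fix the remaining constants, in the following order. Take $M_0,K,\gamma_0$ from Section~\ref{sec:round}, and put $M=2b/(\eps^2\gamma_0)$, $M_1=M_0+M$ and $\gamma=\eps/M$. These determine $\kappa,\delta_0,c_1$ in Section~\ref{sec:learn}. Put $\delta=\eps\delta_0/(3M)$. Choose $J$ large enough for Theorems~\ref{thm:exchange} and~\ref{thm:learn}, which determines $L^*$. Then choose $Q$ large enough for all results above, which determines $c_0$. Finally choose a sufficiently large constant $I_1$.

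The algorithm \textsf{Algo-Parity} keeps, for each block $e$, a list of labels with a probability distribution $\pi_e$. Together with $x\in\cP$ these define a population. It consists of the pairs $(e,\Lambda)$ with $\mu(\Lambda)\le M_0$ and positive mass $x_e\pi_e(\Lambda)/\alpha$. For a run of \textsf{Round} on this population, let $\cB(e,\Lambda)$ be the event that it aborts with $e\in D$ and $S\cap\Lambda=\emptyset$. For every label of $e$, define
\[
\mathrm{loss}(e,\Lambda)=\min(\mu(\Lambda),M_0)+M\Pr[\cB(e,\Lambda)]\in[0,M_1].
\]
Let $\mathrm{loss}(e)$ be its mean under $\pi_e$. The algorithm uses estimates of the losses that lie in $[0,M_1]$ and have error at most $\eps$. The vector $x$ is chosen by online gradient descent.

\begin{proposition}[\cite{Zinkevich}]\label{prop:ogd}
There is a polynomial time rule that chooses $x^i\in\cP$ from the vectors $l^1,\ldots,l^{i-1}\in[0,M_1]^E$ such that, for every such sequence and every $x^*\in\cP$,
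\[
\sum_{i\le I}l^i\cdot x^i\le\sum_{i\le I}l^i\cdot x^*+\OO(nM_1\sqrt I).
\]
\end{proposition}

\noindent\fbox{\begin{minipage}{.96\textwidth}
\textbf{\textsf{Algo-Parity}}, given $N$ and $W$. Repeat the following $I_2=\lceil(nM_1/\eps)^2\rceil$ times, and return the heaviest set recorded.
\begin{enumerate}
\item Obtain $x\in\cP$ from Proposition~\ref{prop:ogd}. Give every block the single label $\emptyset$.
\item Perform $I_1$ iterations of the following steps.
\begin{enumerate}
\item Form the population and fix the seeds for the admissibility tests. Run \textsf{Round} and record its output. Estimate all losses.
\item Multiply each $\pi_e(\Lambda)$ by $1-\mathrm{loss}(e,\Lambda)/(M_1\sqrt{I_1})$, and normalize $\pi_e$.
\item For each block $e$ and label $\Lambda$, obtain $T$ by applying \textsf{Guess} to the process of step (a), the set $\Lambda$ and the event $\cB(e,\Lambda)$. Move a $1/I_1$ fraction of $\pi_e(\Lambda)$ to a new label $\Lambda\cup T$.
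\end{enumerate}
\item Pass to Proposition~\ref{prop:ogd} the vector $l$, where $l_e$ is the average of $\mathrm{loss}(e)$ over the $I_1$ iterations.
\end{enumerate}
\end{minipage}}
\medskip

Every block has at most $2^{I_1}$ labels, so the running time is polynomial. The update of the labels follows the conversion of mistake bounds into regret bounds in~\cite{BPS}.

\begin{lemma}\label{lem:inner}
For every $x\in\cP$, the vector $l$ of Step 3 satisfies $\E\,l(O)\le(1+\OO(\eps))W$.
\end{lemma}
\begin{proof}
Take the sets $C_o$ that Theorem~\ref{thm:exchange} gives for $x$, with $\omega$ independent of the algorithm. For each $o\in O$ we follow one label through the iterations, starting from $\emptyset$. If $\mu(C_o)>M$, we never change it, and its loss is at most $M<\mu(C_o)$. Otherwise we switch from $\Lambda$ to the new label $\Lambda\cup T$ exactly when $T$ satisfies~\eqref{eq:progress} for $C=C_o$. There are at most $M/c_1$ switches, and we always have $\mu(\Lambda)\le\mu(C_o)+\eps$.

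Call an iteration \emph{tame} for $(\omega,o)$ if its process satisfies $\Pr[\cB(o,C_o)]\le\delta_0$. By Lemma~\ref{lem:abort} and Markov's inequality, each iteration is tame except with probability $3\delta/\delta_0=\eps/M$ over $(\omega,o)$. Suppose that $\mu(C_o)\le M$, that an iteration is tame, and that $\Pr[\cB(o,\Lambda)]\ge\gamma$. Then~\eqref{eq:promise} holds, and by Theorem~\ref{thm:learn} we switch with probability at least $c_0$. So the expected number of such iterations is at most $M/(c_0c_1)$.

Hence, for random $(\omega,o)$, the followed label has expected average loss at most
\[
\E\,\mu(C_o)+\eps+M\Big(\gamma+\frac\eps M+\frac M{c_0c_1I_1}\Big)\le\frac{(1+\delta)W}N+4\eps.
\]

Now omit the normalization in Step 2(b). The total weight of the labels of $o$ ends at no more than $\exp(-\sqrt{I_1}\,l_o/M_1)$. If the followed label has average estimated loss $l^*$, its own weight ends at no less than
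\[
(1-1/I_1)^{I_1}\cdot I_1^{-M/c_1}\cdot\exp(-\sqrt{I_1}\,l^*/M_1-1).
\]
Here we used $\ln(1-a)\ge-a-a^2$ for $0\le a\le1/2$. Therefore
\[
l_o\le l^*+M_1\big(3+(M/c_1)\ln I_1\big)/\sqrt{I_1}\le l^*+\eps.
\]
Sum over $O$ and use $N\le W$.
\end{proof}

\begin{lemma}\label{lem:bounded}
For $\alpha\ge\alpha_0(\eps,b)$ there is a randomized polynomial time algorithm for $b$-bounded instances that always returns a feasible set $A$ with $f(A)\ge(1-\eps)w(A)$. With probability at least $1-2^{-n-\alpha}$ we have $w(A)\ge(4-\OO(\eps))w(O)/\alpha$ for every feasible $O$ with $f(O)=w(O)$.
\end{lemma}
\begin{proof}
Let $O$ be a heaviest such set, which we may assume to be nonempty. To ensure $N\ge\alpha^2$, take the direct sum of $\alpha^2$ copies of the instance, with the objectives added. At the end, restrict the output to the copy in which it is heaviest. We try all polynomially many values of $N$ and $W$, and we consider the correct ones.

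The incidence vector of $O$ lies in $\cP$. By Proposition~\ref{prop:ogd} and Lemma~\ref{lem:inner}, a uniformly random one of the $I_1I_2$ iterations satisfies $\E\sum_ex_e\,\mathrm{loss}(e)\le(1+\OO(\eps))W$. By Markov's inequality, with probability $\Omega(\eps)$ it satisfies
\[
\sum_ex_e\,\mathrm{loss}(e)\le(1+\OO(\eps))W\le2W.
\]

In such an iteration, $\sum_vz_v\mu(\Lambda_v)\le(1+\OO(\eps))W/\alpha$. The pairs excluded from the population have total mass at most $2W/(\alpha M_0)$, so $\sum_vz_vw_v\ge(1-2\eps)W/\alpha$. Lemma~\ref{lem:process} gives $M\gamma_0N\Pr[\text{abort}]\le2W$, so \textsf{Round} aborts with probability at most $\eps^2$. Thus Theorem~\ref{thm:round} applies.

The weight of the output is polynomially bounded. It is therefore at least its expectation minus $\eps W/\alpha$ with inverse polynomial probability. Polynomially many repetitions complete the proof.
\end{proof}

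\subsection{General instances}\label{sec:general}

We remove the bound on the weights by the standard device of weight ranges separated by gaps, which is also used in~\cite{HM}.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there are an integer $\alpha_0$ and a randomized polynomial time algorithm with the following property. Given an instance of \subparity{} with $\alpha\ge\alpha_0$, it returns a feasible set $A$, and with probability at least $2/3$,
\[
f(A)\ge\frac{\mathrm{OPT}}{(1/4+\eps)\alpha}.
\]
The degree of the polynomial depends only on $\eps$.
\end{theorem}
\begin{proof}
It suffices to reach $(4-\OO(\eps))\mathrm{OPT}/\alpha$. We may assume that $f(\emptyset)=0$, that $k=1/\eps$ is an even integer, and that $f_{\max}=\max_ef(\{e\})>0$.

For each shift $s\in\{0,\ldots,k-1\}$ we do the following, and we return the best result. Put $u_j=k^{kj+s}$, and call $[ku_j,u_{j+1})$ the $j$th \emph{range}. Starting from $A=\emptyset$, process in decreasing order the ranges that meet $[\eps f_{\max}/n,f_{\max}]$.

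For range $j$, contract the blocks of $A$. For every block $e$ with $r(e\mid A)=\alpha$, create one parallel copy of $e$ for each integer weight in $[k/2,k^k]$. On sets of copies use the objective
\[
f_j(X)=\min_{X'\subseteq X}\big(f(X'\mid A)/u_j+w(X\setminus X')\big),
\]
where $f$ is applied to the underlying blocks. This is the restriction of a polymatroid to a box. So it is monotone and submodular, and it can be evaluated by submodular minimization~\cite[Chapters~44 and~45]{Schrijver}. The instance is $k^k$-bounded. Apply Lemma~\ref{lem:bounded}, and add the blocks of its output $A_j$ to $A$. This increases $f(A)$ by at least $(1-\eps)u_jw(A_j)$. We repeat each call often enough that all calls succeed with probability at least $2/3$.

Suppose that they do, and that the final set has $f(A)<4\,\mathrm{OPT}/\alpha$. Then $\sum_ju_jw(A_j)\le8\,\mathrm{OPT}/\alpha$. Order an optimal solution $O$ and put $a_o=f(o\mid O_{<o})$. For some shift, the blocks whose values $a_o$ lie in the processed ranges have total value at least $(1-2\eps)\mathrm{OPT}$. We fix this shift and account for two further losses.

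First, after adding $A_j$ we delete at most $\alpha|A_j|\le2\eps\alpha\,w(A_j)$ blocks of $O$ in lower ranges, so that the remaining blocks of the lower ranges have deficiency zero over $A$. This is possible by the augmentation axiom. Each deleted block has $a_o<u_j$. So all deletions together lose at most $16\eps\,\mathrm{OPT}$.

Second, let $a'_o=f(o\mid O_{<o}\cup A)$ at the time when the range of $o$ is processed. By submodularity and monotonicity, $\sum_o(a_o-a'_o)$ is at most the final value of $f(A)$. We delete the blocks with $a'_o<a_o/2$, which loses at most $8\,\mathrm{OPT}/\alpha$.

Let $O_j$ consist of the remaining blocks of range $j$, taking the copy of $o$ with weight $\lfloor a'_o/u_j\rfloor$. Rounding loses at most $u_j\le\eps a_o$ for each block. The set $O_j$ is feasible in the $j$th instance, and $f_j(O_j)=w(O_j)$ by submodularity. For $\alpha\ge1/\eps$ we have $\sum_ju_jw(O_j)\ge(1-\OO(\eps))\mathrm{OPT}$. Lemma~\ref{lem:bounded} now gives $f(A)\ge(4-\OO(\eps))\mathrm{OPT}/\alpha$.
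\end{proof}

\section{Tight Bounds for Parity and Matroid Intersection}\label{sec:tight}

In an \emph{$\alpha$-matchoid} we are given several matroids on subsets of a set $E$, and every $e\in E$ lies in at most $\alpha$ of them. A set is feasible if its part in each matroid is independent. Take the direct sum of the matroids, let the block of $e$ consist of its copies, and pad the block with free elements. This turns an $\alpha$-matchoid, and in particular the intersection of $\alpha$ matroids, into an instance of \parity{}. For the graphic matroids of the color classes, it is the reduction in~\cite{APSZ}. So Theorem~\ref{thm:main} applies to \textsc{Maximum Simultaneous Acyclic Subgraph} with any monotone submodular objective, provided that each edge carries at most $\alpha$ colors.

\begin{proposition}[{\cite[Theorems~1.3 and~1.5]{HM}}]\label{prop:hard}
Let $\eps>0$ and let $\alpha$ be sufficiently large. Approximating unweighted \textsc{$\alpha$-Dimensional Matching} within $\alpha/(4+\eps)$ is NP-hard under randomized reductions. For unweighted \textsc{$\alpha$-Matroid Intersection} and \parity{}, no randomized algorithm with polynomially many independence queries achieves this ratio.
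\end{proposition}

\textsc{$\alpha$-Dimensional Matching} is the intersection of $\alpha$ partition matroids, and partition matroids are linear. Theorem~\ref{thm:main} and Proposition~\ref{prop:hard} therefore give the following theorem.

\begin{theorem}
The best ratio of a randomized polynomial time algorithm is $(1/4+o(1))\alpha$ for each of the following problems:
\begin{itemize}
\item \parity{} with the cardinality objective, with nonnegative weights, or with a monotone submodular objective;
\item maximizing a monotone submodular function over the intersection of $\alpha$ matroids, or over an $\alpha$-matchoid.
\end{itemize}
In the oracle model this holds unconditionally. For linear matroids given by matrices it holds unless $\mathrm{NP}\subseteq\mathrm{BPP}$.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{APSZ} A.~Agrawal, F.~Panolan, S.~Saurabh, and M.~Zehavi, \emph{Simultaneous feedback edge set: A parameterized perspective}, ISAAC 2016; arXiv:1611.07701.

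\bibitem{BPS} S.~Ben-David, D.~P\'al, and S.~Shalev-Shwartz, \emph{Agnostic online learning}, COLT 2009.

\bibitem{FW} M.~Feldman and J.~Ward, \emph{Submodular maximization over a matroid $k$-intersection: Multiplicative improvement over greedy}, arXiv:2602.08473, 2026.

\bibitem{FNW} M.~L.~Fisher, G.~L.~Nemhauser, and L.~A.~Wolsey, \emph{An analysis of approximations for maximizing submodular set functions II}, Mathematical Programming Study, 8 (1978), pp.~73--87.

\bibitem{FKN} E.~Friedgut, G.~Kalai, and A.~Naor, \emph{Boolean functions whose Fourier transform is concentrated on the first two levels}, Advances in Applied Mathematics, 29 (2002), pp.~427--437.

\bibitem{HM} M.~Hajiaghayi and D.~Mittal, \emph{Settling the approximability of $k$-set packing, $k$-dimensional matching, and $k$-matroid intersection}, arXiv:2612.07662, 2026.

\bibitem{Hu} M.~Hu, J.~Ma, J.~Wu, A.~Zhang, and Y.~Chen, \emph{Almost tight bound for weighted $k$-set packing}, arXiv:2612.06893, 2026.

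\bibitem{LST} E.~Lee, O.~Svensson, and T.~Thiery, \emph{Asymptotically optimal hardness for $k$-set packing and $k$-matroid intersection}, STOC 2025; arXiv:2409.17831.

\bibitem{LSV} J.~Lee, M.~Sviridenko, and J.~Vondr\'ak, \emph{Matroid matching: The power of local search}, SIAM Journal on Computing, 42 (2013), pp.~357--379.

\bibitem{Lovasz} L.~Lov\'asz, \emph{Matroid matching and some applications}, Journal of Combinatorial Theory, Series B, 28 (1980), pp.~208--236.

\bibitem{Marx} D.~Marx, \emph{A parameterized view on matroid optimization problems}, Theoretical Computer Science, 410 (2009), pp.~4471--4479.

\bibitem{ODonnell} R.~O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem{Schrijver} A.~Schrijver, \emph{Combinatorial Optimization: Polyhedra and Efficiency}, Springer, 2003.

\bibitem{ST1} N.~Singer and T.~Thiery, \emph{Better approximation for weighted $k$-matroid intersection}, STOC 2025; arXiv:2411.19366.

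\bibitem{ST2} N.~Singer and T.~Thiery, \emph{Submodular maximization over many matroids via ordered local search}, arXiv:2607.00843, 2026.

\bibitem{Zinkevich} M.~Zinkevich, \emph{Online convex programming and generalized infinitesimal gradient ascent}, ICML 2003, pp.~928--936.

\end{thebibliography}

\end{document}
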